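\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{df}{Definition}

\newcommand{\BC}{\mathbb C}
\newcommand{\BN}{\mathbb N}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\esc}{\operatorname{esc}}
\newcommand{\esi}{\varepsilon}
\newcommand{\curle}{\preccurlyeq}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Borel-stable ideals and the dimension of Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

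\begin{abstract}
Let $\cH^n_d$ be the Hilbert scheme of $n$ points in $\BC^d$, where $d\ge3$ is fixed. Its dimension is known to grow like $n^{2-2/d}$. We find the leading coefficient by proving that
$\dim\cH^n_d=\frac{d^2}{4}(d!)^{-2/d}\,n^{2-2/d}+O(n^{2-3/d})$.
For instance, $\dim\cH^n_3=(3n/4)^{4/3}+O(n)$. The proof passes to a Borel-stable ideal and then uses the fact that a certain nilpotent variety is half-dimensional. We also prove, for every $d$, the conjecture of Brian\c con and Iarrobino that a power of the maximal ideal has the largest tangent space among the ideals of its colength.
\end{abstract}
\maketitle

\section*{Introduction}

\noindent
Let $S=\BC[x_1,\dots,x_d]$, where $d\ge3$, and let $\m=(x_1,\dots,x_d)$. The ideals of codimension $n$ in $S$ are the points of the \emph{Hilbert scheme} $\cH^n_d$. Those supported at the origin form the \emph{punctual} Hilbert scheme. The group $G=GL_d$ acts on both, and we fix the Borel subgroup $B\subset G$ that preserves the flag $\langle x_1\rangle\subset\langle x_1,x_2\rangle\subset\cdots$. Write $N_k=\binom{k+d-1}{d-1}$ for the number of monomials of degree $k$, and set $c_d=d^2(d!)^{-2/d}$. If $n$ is the colength of $\m^k$, then $N_k^2\sim c_d\,n^{2-2/d}$ as $k\to\infty$.

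Reduced subschemes depend on $dn$ parameters. Iarrobino~\cite{iar} discovered that the ideals between $\m^{k+1}$ and $\m^k$ form much larger families, of dimension up to $\lfloor N_k^2/4\rfloor$. Brian\c con and Iarrobino~\cite{bi} then showed that $n^{2-2/d}$ is the correct order of growth of $\dim\cH^n_d$, which left the problem of finding the asymptotics. The upper bounds known to us come from tangent spaces. For $d=3$, Ramkumar and Sammartano~\cite{rs} obtained the leading coefficient $\frac43c_3$, and the theorem of Mackenzie and Rezaee~\cite{mr} lowers it to $c_3\approx2.73$. Iarrobino's families give $\frac14c_3\approx0.68$. No uniform estimate of tangent spaces can close this gap, because the tangent space at $\m^k$ has dimension $N_{k-1}N_k$.

We show that the lower bound is the true one:
\[
  \dim\cH^n_d=\tfrac14\,c_d\,n^{2-2/d}+O(n^{2-3/d})\qquad\text{for every } d\ge3,
\]
and likewise for the punctual Hilbert scheme (Theorem~\ref{thm:main}). For $d=3$ there is the explicit inequality $\dim\cH^n_3\le(3n/4)^{4/3}+4n$, valid for all $n$ (Theorem~\ref{thm:three}).

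The plan of the proof is taken from Panyushev and Yakimova~\cite{py}, who bound the dimension of a linear subspace in the closure of a nilpotent orbit. They move the subspace to a $B$-fixed point of a Grassmannian, where it falls into a variety known to be half-dimensional. An ideal is also a subspace, and the reduction to $B$-stable ideals is classical~\cite{har,bi}. What is new here is a counterpart of the second step. At a $B$-stable ideal, we degenerate $\BC^d$ to the product of $\BC^{d-2}$ and a pair of planes. Modules supported on the pair of planes are controlled by the nilpotent variety of a cyclic quiver, which is half-dimensional. This bounds the local dimension of $\cH^n_d$ by a number read off from the monomials outside the ideal (Theorem~\ref{thm:bound}). That number is estimated in Section~\ref{sect:three} for $d=3$, and in Section~\ref{sect:higher}, by a different argument, for $d\ge4$.

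A variant of the count applies to tangent spaces, and there it is exact. It was conjectured in~\cite{bi} that $\m^k$ has the largest tangent space among all ideals of the same colength. The case $d=3$ was proved up to a factor $\frac43$ in~\cite{rs} and in full in~\cite{mr}. We prove the conjecture for all $d$ (Theorem~\ref{thm:BI}). It follows that the dimension of $\cH^n_d$ is asymptotically one quarter of the largest dimension of its tangent spaces.

{\bf Notation}. We write $x=x_{d-2}$, $y=x_{d-1}$, $z=x_d$, and the letter $u$ is reserved for monomials in $x_1,\dots,x_{d-3}$. Further, $\BN=\{0,1,2,\dots\}$ and $a_+=\max(a,0)$. The local dimension of a variety at a point $P$ is $\dim_P$, and $T_P$ is the Zariski tangent space. Constants implied by $O(\cdot)$ depend on $d$ only.

\section{Preliminaries on Hilbert schemes and staircases}

\subsection{Commuting matrices.}
Let $\cC\subset(\mathfrak{gl}_n)^d$ be the scheme of commuting $d$-tuples. The pairs formed by a tuple and a cyclic vector make up an open subscheme of $\cC\times\BC^n$, which is a principal $GL_n$-bundle over $\cH^n_d$, see e.g.~\cite[Section~3]{js}. Therefore, if $P\in\cC$ is the tuple of multiplications by the variables on $S/J$, then
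\begin{equation}\label{eq:comm}
 \dim_J\cH^n_d=\dim_P\cC+n-n^2,\qquad \dim T_J\cH^n_d=\dim T_P\cC+n-n^2 .
\end{equation}
One also has $T_J\cH^n_d=\Hom_S(J,S/J)$.

\subsection{$B$-stable ideals.}\label{subs:borel}
Every nonempty closed $G$-stable subset of $\cH^n_d$ contains a $B$-stable ideal. Indeed, along with an ideal, it contains its homogeneous limit under scaling. So it meets the punctual Hilbert scheme, which is closed in a Grassmannian of subspaces of $S/\m^n$, and Borel's fixed point theorem applies to the intersection. In particular, both $\dim_J\cH^n_d$ and $\dim T_J\cH^n_d$ attain their maxima at $B$-stable ideals.

For a monomial $\mu=x_1^{a_1}\cdots x_d^{a_d}$, set $s_i(\mu)=a_1+\dots+a_i$ and $s_0(\mu)=0$. Write $\mu\curle\mu'$ if $s_i(\mu)\le s_i(\mu')$ for all $i$. A finite lower ideal of this poset is called a \emph{staircase}. If $J$ is $B$-stable, then $J$ is monomial, and the set $D$ of monomials outside $J$ is closed under division and under replacing a factor $x_i$ with $x_{i+1}$. These operations generate $\curle$, so $D$ is a staircase. For any monomial $\nu$, the set $D:\nu=\{\mu\mid\mu\nu\in D\}$ is again a staircase.

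\subsection{Sections of a staircase.}\label{subs:fkg}
We need the following case of the FKG inequality~\cite{fkg}: \emph{the mean of a non-increasing function over a nonempty lower ideal of a finite distributive lattice is at least its mean over the whole lattice.} Our lattices are sets of integer vectors closed under coordinatewise maximum and minimum.

For $j\ge1$ and $k\in\BN$, let $h_j(k)=\binom{k+j-1}{j}$ be the number of monomials of degree $<k$ in $j$ variables. Extend $h_j$ to $[0,\infty)$ by linear interpolation, and put $h_0=1$. Then
\begin{equation}\label{eq:pascal}
 h_j(t)-h_{j-1}(t)=h_j(t-1)\qquad (t\ge1).
\end{equation}
Let $D_j$ be the set of monomials of $D$ that involve only $x_1,\dots,x_j$. For $j\ge1$, define the real number $\kappa_j(D)$ by $h_j(\kappa_j(D))=|D_j|$. The next lemma is a form of well-known estimates for hyperplane sections, cf.~\cite{bi,gr}.

\begin{lm}\label{lm:kappa}
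For any staircase $D$, one has $\kappa_1(D)\le\dots\le\kappa_d(D)$. In particular, $|D_j|=O(|D|^{j/d})$.
\end{lm}
\begin{proof}
If $x_j$ occurs in $p\in D_j$ with exponent $a$, then the $a+1$ monomials $p\,(x_{j+1}/x_j)^c$, $0\le c\le a$, lie in $D_{j+1}$, and each of them determines $p$. On the lattice of monomials of degree $\tau$ in $j$ variables, the function $a+1=\tau+1-s_{j-1}$ is non-increasing. Its mean is $\binom{\tau+j}{j}/\binom{\tau+j-1}{j-1}=(\tau+j)/j$. Hence
\[
 |D_{j+1}|\ge\sum_{p\in D_j}(\deg p+j)/j .
\]
Let $\kappa=\kappa_j(D)$. Among all sets of $h_j(\kappa)$ monomials, this sum is least when one takes all monomials of degree $<\lfloor\kappa\rfloor$ and the fraction $\kappa-\lfloor\kappa\rfloor$ of those of degree $\lfloor\kappa\rfloor$. It then equals $h_{j+1}(\kappa)$.
\end{proof}

\subsection{Iarrobino's families.}
The construction of~\cite{iar} is easily adapted to an arbitrary $n>d$. Let $k$ be the largest integer with $h_d(k+1)\le n$, and write $n=h_d(k)+\lfloor N_k/2\rfloor+t$ with $t\ge0$. Let $J$ be generated by $z^{k+t}$ and the monomials of degree $k$ other than $z^k$. Then $J$ has colength $h_d(k)+t$, and $\dim J/\m J=N_k$. Any subspace of codimension $\lfloor N_k/2\rfloor$ in $J$ that contains $\m J$ is an ideal of colength $n$. As $k=(d!\,n)^{1/d}+O(1)$, the punctual Hilbert scheme contains a Grassmannian of dimension
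\begin{equation}\label{eq:lower}
 \lfloor N_k^2/4\rfloor=\tfrac14c_d\,n^{2-2/d}+O(n^{2-3/d}).
\end{equation}

\section{A bound at a $B$-stable ideal}\label{sect:bound}

\noindent
Here we reduce the problem to a count of monomials. The geometric input is the lemma below. It rests on the half-dimensionality of the nilpotent variety of a cyclic quiver, cf.~\cite[\S12]{lus}, which takes the place held in~\cite{py} by the theorem of Spaltenstein and Steinberg. The passage to the quiver is the McKay correspondence, as used for Hilbert schemes of Kleinian singularities in~\cite{cggs}. For other applications of half-dimension arguments to commuting matrices, see~\cite{lns}.

\begin{lm}\label{lm:half}
The variety of triples $(X,Y,Z)$ of commuting nilpotent $n\times n$ matrices with $XY=0$ has dimension at most $n^2$.
\end{lm}
\begin{proof}
Let $\ell=n+2$, and grade $R=\BC[\xi,\eta]$ by $\BZ/\ell$, with $\deg\xi=1$ and $\deg\eta=-1$. The subring $R_0$ is generated by $\xi^\ell,\eta^\ell,\xi\eta$, subject to the single relation $\xi^\ell\eta^\ell=(\xi\eta)^\ell$. Since $XY=0=Z^\ell$, a triple makes $\BC^n$ an $R_0$-module. Consider the graded $R$-module $M=R\otimes_{R_0}\BC^n$. It is generated by $M_0=\BC^n$, and $\xi$ acts on it nilpotently. As $R_i$ is generated over $R_0$ by $\xi^i$ and $\eta^{\ell-i}$ for $0<i<\ell$, we have $v_i:=\dim M_i\le2n$. So only finitely many vectors $(v_i)$ occur, and it suffices to treat one of them.

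Fix the graded space $M$, and set $E=\bigoplus_i\Hom(M_i,M_{i+1})$. The trace form identifies $E^*$ with $\bigoplus_i\Hom(M_{i+1},M_i)$. By the graded Jordan normal form, $H=\prod_iGL(M_i)$ has finitely many nilpotent orbits in $E$. An element $\eta\in E^*$ annihilates the tangent space to $H\cdot\xi$ at $\xi$ exactly when $[\xi,\eta]=0$. Thus
\[
 \Lambda=\{(\xi,\eta)\in E\oplus E^*\mid \xi\text{ is nilpotent and }[\xi,\eta]=0\}
\]
is a finite union of conormal bundles, and $\dim\Lambda=\dim E=\sum_iv_iv_{i+1}$.

Let $\Lambda^\circ\subset\Lambda$ be the open subset where $M_0$ generates $M$. Our triples lie in the image of the map $(\xi,\eta)\mapsto(\xi^\ell,\eta^\ell,\xi\eta)|_{M_0}$ defined on $\Lambda^\circ$. The group $\prod_{i\ne0}GL(M_i)$ acts on $\Lambda^\circ$ with trivial stabilisers and preserves the fibres of this map. Hence the dimension of the image is at most
\[
 \sum_iv_iv_{i+1}-\sum_{i\ne0}v_i^2=n^2-\frac12\sum_i(v_i-v_{i+1})^2\le n^2 .\qedhere
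\]
\end{proof}

A monomial of the form $u(xy)^i$ is called \emph{diagonal}, and $\Delta(D)$ is the set of diagonal monomials in a staircase $D$.

\begin{df}
A monomial $\mu\in D$ \emph{escapes} $p\in\Delta(D)$ if one of the following holds:
\begin{itemize}
\item[$(+)$] $\deg_x\mu\ge\deg_y\mu$, and there is $\nu=x^az^c$ such that $\nu p\notin D$ and $\nu\mu\in D$;
\item[$(-)$] $\deg_x\mu<\deg_y\mu$, and there is $\nu=y^b$ such that $\nu p\notin D$ and $\nu\mu\in D$.
\end{itemize}
Let $\esc(p)$ be the number of such $\mu$, and set $e(D)=\sum_{p\in\Delta(D)}\bigl(|D|-\esc(p)\bigr)$.
\end{df}

\begin{thm}\label{thm:bound}
If $J\in\cH^n_d$ is $B$-stable, with staircase $D$, then
\[
 \dim_J\cH^n_d\le e(D)+(d-3)\,n\,|D_{d-3}|+3n .
\]
\end{thm}
\begin{proof}
Identify $S/J$ with $\BC^n$ by means of the basis $D$. Let $\cF$ be the variety of tuples $(\esi;X_1,\dots,X_{d-3},X,Y,Z,W)$, where $\esi\in\BC$, the $d+1$ matrices commute, and $XY=\esi W$. For $\esi\ne0$, forgetting $W$ identifies the fibre $\cF_\esi$ with $\cC$.

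We define a section $\esi\mapsto P_\esi$ of $\cF\to\BC$. The operators $X_i$, $Z$, $W$ are the multiplications by $x_i$, $z$, $xy$ on $S/J$, and for $\mu\in D$,
\[
 X\mu=\begin{cases}x\mu,&\deg_x\mu\ge\deg_y\mu,\\ \esi x\mu,&\text{otherwise};\end{cases}
 \qquad
 Y\mu=\begin{cases}y\mu,&\deg_y\mu\ge\deg_x\mu,\\ \esi y\mu,&\text{otherwise}.\end{cases}
\]
For $\esi\ne0$, the operator $\mu\mapsto\esi^{\min(\deg_x\mu,\,\deg_y\mu)}\mu$ conjugates the multiplications by $x_i,x,y,z,xy$ into $X_i,X,Y,Z,\esi W$. Hence $P_\esi\in\cF_\esi$, and by continuity $P_0\in\cF_0$. The local dimension of fibres is upper semicontinuous on the source (Chevalley's theorem). So \eqref{eq:comm} gives
\begin{equation}\label{eq:degen}
 \dim_J\cH^n_d\le\dim_{P_0}\cF_0+n-n^2 .
\end{equation}

Next, we estimate two centralisers at $P_0$. As a $\BC[X,Y,Z]$-module, $\BC^n$ is generated by $\Delta(D)$. An endomorphism of this module sends $p\in\Delta(D)$ into the kernel of every monomial in $X,Y,Z$ that kills $p$. Each of these kernels is spanned by a subset of $D$, and their intersection contains no monomial that escapes $p$. Thus the centraliser of $X,Y,Z$ has dimension at most $e(D)$. As a $\BC[X,Y,Z,W]$-module, $\BC^n$ is generated by $D_{d-3}$. Thus the centraliser of $X,Y,Z,W$ has dimension at most $n|D_{d-3}|$. Both inequalities persist on an open neighbourhood $U$ of $P_0$ in $\cF_0$.

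Let $U'\subset U$ be the locus where $X+Y$ and $Z$ are nilpotent. It contains $P_0$ and is cut out by $2n$ equations, so $\dim_{P_0}\cF_0\le\dim U'+2n$. On $U'$, both $X$ and $Y$ are nilpotent, because $XY=YX=0$. Now choose first $(X,Y,Z)$, then $W$, and then $X_1,\dots,X_{d-3}$. Lemma~\ref{lm:half} and the two estimates show that
\[
 \dim U'\le n^2+e(D)+(d-3)\,n\,|D_{d-3}| .
\]
It remains to substitute this in \eqref{eq:degen}.
\end{proof}

Since $n|D_{d-3}|=O(n^{2-3/d})$ by Lemma~\ref{lm:kappa}, Section~\ref{subs:borel} yields

\begin{cl}\label{cl:reduction}
$\dim\cH^n_d\le\max_De(D)+O(n^{2-3/d})$, where $D$ runs over the staircases of size $n$.
\end{cl}

\begin{ex}
For $J=\m^k$, a monomial $\mu$ escapes $p$ exactly when $\deg\mu<\deg p$. Hence $e(D)$ is the number of pairs $(p,\mu)\in\Delta(D)\times D$ with $\deg p\le\deg\mu$. This is asymptotic to $\frac14N_k^2$, whereas $\dim T_J\cH^n_d\sim N_k^2$.
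\end{ex}

\section{Points in three-space}\label{sect:three}

\noindent
For $d=3$, the estimate of $e(D)$ comes down to an inequality for Young diagrams, that is, for finite subsets $\Gamma\subset\BN^2$ closed under decreasing the coordinates. Call $\Gamma$ \emph{steep} if $(a+1,c)\in\Gamma$ implies $(a,c+1)\in\Gamma$. For $m\ge1$, set
\[
 C_m(\Gamma)=\{v\in\BN^2\mid v+w\in\Gamma\ \text{ for some } w\in\BN^2 \text{ with } w+(m,m)\notin\Gamma\}.
\]
For a large triangle $\Gamma=\{a+c<k\}$, one has $|C_m(\Gamma)|=2m^2+m$. Other diagrams may give less for a single $m$, but not on average.

\begin{lm}\label{lm:young}
If\/ $\Gamma$ is steep, $\rho\ge1$, and $(\rho,\rho)\in\Gamma$, then
$\sum_{m=1}^\rho|C_m(\Gamma)|\ge\sum_{m=1}^\rho(2m^2+m)$.
\end{lm}
\begin{proof}
Let $f(a)=\#\{c\mid(a,c)\in\Gamma\}$ be the height of column $a$, and $g(c)=\#\{a\mid(a,c)\in\Gamma\}$ the length of row $c$. By steepness, $f$ decreases strictly until it vanishes, and $g(c)-g(c+1)\in\{0,1\}$. Deleting the bottom row preserves steepness and can only shrink $C_m(\Gamma)$. So we may assume that $g(\rho)=\rho+1$. Then
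\begin{equation}\label{eq:fg}
 \rho+1\le g(m)\le2\rho+1-m\le f(m)\qquad(1\le m\le\rho).
\end{equation}
Let $Q$ be the set of $c$ such that $g(c)=g(c+1)>0$. We count the elements $(a,c)$ of $C_m(\Gamma)$ in two disjoint ranges.

\textbullet\quad For $a<m$, use $w=(g(m)-m,0)$. This gives one element for each cell of $\Gamma$ in the columns $g(m)-m,\dots,g(m)-1$. The rows $c<m$ contribute $m^2$ cells, and a row $c\ge m$ contributes $(m+g(c)-g(m))_+$ cells. The nonempty rows $c\ge m$ with $c\notin Q$ have each of the lengths $1,\dots,g(m)$ once. The total is
\[
 m^2+\binom{m+1}2+\sum_{c\in Q,\ c\ge m}(m+g(c)-g(m))_+ .
\]

\textbullet\quad For $a\ge m$, use $w=(0,f(m)-m)$. This gives one element for each cell of $\Gamma$ in the columns $\ge m$ and the rows $f(m)-s$, $1\le s\le m$. As $g(f(m)-1)=m+1$, the row $f(m)-s$ contributes $s-\#\{c\in Q\mid f(m)-s\le c<f(m)\}$ cells. Since $c<f(m)$ means that $g(c)>m$, the total is
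\[
 \binom{m+1}2-\sum_{c\in Q,\ g(c)>m}(m+1+c-f(m))_+ .
\]

Add the two totals and sum over $m$. It suffices to prove that $G_c\ge L_c$ for each $c\in Q$, where
\[
 G_c=\sum_{m=1}^{\min(c,\,\rho)}(m+g(c)-g(m))_+,\qquad
 L_c=\sum_{m=1}^{\min(g(c)-1,\,\rho)}(m+1+c-f(m))_+ .
\]
Put $\varphi(t)=\sum_{j\ge0}(t-2j)_+$.

Suppose that $c\le\rho$. For $m\le c$ we have $g(m)\le g(c)+c-m$, so $G_c\ge\sum_{m=1}^c(2m-c)_+=\varphi(c)$. By \eqref{eq:fg}, $L_c\le\sum_{m=1}^\rho(c-2(\rho-m))_+\le\varphi(c)$.

Suppose that $c>\rho$, and let $a=g(c)\le\rho+1$. By \eqref{eq:fg}, $G_c\ge\sum_{m=1}^\rho(a-1-2(\rho-m))_+=\varphi(a-1)$. Since $g(c+1)=a$, we have $f(a-1)\ge c+2$, whence $f(m)\ge c+1+a-m$ for $m\le a-1$. Thus $L_c\le\sum_{m=1}^{a-1}(2m-a)_+\le\varphi(a-1)$.
\end{proof}

\begin{thm}\label{thm:three}
Let $d=3$.
\begin{itemize}
\item[\sf(i)] If $D$ is a staircase with $|D|=n$ and $|\Delta(D)|=r$, then $e(D)\le rn-\frac13r^2(r^2-1)$.
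\item[\sf(ii)] For every $n$, one has $\dim\cH^n_3\le(3n/4)^{4/3}+4n$.
\end{itemize}
\end{thm}
\begin{proof}
(i) The diagonal monomials of $D$ are $p_i=(xy)^i$, $0\le i<r$. Take $i<j<r$ and put $m=j-i$. We count the monomials $\mu$ with $\min(\deg_x\mu,\deg_y\mu)=i$ that escape $p_j$.

Let $b\ge1$ be least with $y^bp_j\notin D$. If $\mu=p_iy^{b'}z^c$ with $b'\ge1$ and $b'+c<2m$, then $y^b\mu\curle y^{b-1}p_j\in D$. These $2m^2-m$ monomials escape $p_j$ by $(-)$.

The Young diagram $\Gamma_i=\{(a,c)\mid p_ix^az^c\in D\}$ is steep. If $(a+m,c+m)\notin\Gamma_i$, then $p_jx^az^c\notin D$, because $p_ix^{a+m}z^{c+m}\curle p_jx^az^c$. So for each $(a',c')\in C_m(\Gamma_i)$, the monomial $p_ix^{a'}z^{c'}$ escapes $p_j$ by $(+)$.

For $\rho=r-1-i$, we have $p_i(xz)^\rho\curle p_{r-1}$, so $(\rho,\rho)\in\Gamma_i$. Applying Lemma~\ref{lm:young} to each $\Gamma_i$ with $i<r-1$, we get
\[
 \sum_j\esc(p_j)\ge\sum_{0\le i<j<r}4(j-i)^2=\tfrac13r^2(r^2-1).
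\]

(ii) The maximum of $rn-\frac13r^4$ over real $r$ is $(3n/4)^{4/3}$. Also $r^2\le n$, since $p_{r-1}$ has $r^2$ divisors. Now use (i), Theorem~\ref{thm:bound}, and Section~\ref{subs:borel}.
\end{proof}

\section{Points in higher dimensions}\label{sect:higher}

\noindent
For $d\ge4$, it is enough to take pure powers of $x$ in condition $(+)$. Given a staircase $E$, let $E^+$ (resp.\ $E^-$) be the set of $\mu\in E$ with $\deg_x\mu>\deg_y\mu$ (resp.\ $\deg_x\mu<\deg_y\mu$). Set
\[
 \Phi(r)=\frac1{d!}\bigl(2\,(d-2)!\,r\bigr)^{d/(d-2)} .
\]
To leading order, this is the colength of the power of $\m$ whose staircase has $r$ diagonal monomials.

\begin{lm}\label{lm:iso}
Let $d\ge4$. If $E$ is a staircase and $r=|\Delta(E)|$, then
\[
 |E^-|\ge|E^+|\ge\tfrac12\Phi(r)-O\bigl(r^{(d-1)/(d-2)}\bigr).
\]
\end{lm}
\begin{proof}
Interchanging $x$ and $y$ embeds $E^+$ in $E^-$, which gives the first inequality.

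Let $v=x_{d-3}$. Write a diagonal monomial as $p=u'v^l(xy)^i$, where $u'$ involves only $x_1,\dots,x_{d-4}$, and set $\omega(p)=i(i+l)$. To $p\in\Delta(E)$ we attach the monomials $u'v^{l'}x^ay^bz^c$ of two kinds:
\begin{itemize}
\item $l'=l$, \ $0\le b<a\le i$, \ and $a+b+c\in\{2i-1,2i\}$;
\item $0\le l'\le l-2$, \ $a=l+i-l'$, \ and $b+c=i$.
\end{itemize}
All of them are $\curle p$ and lie in $E^+$. Each of them determines $p$. Indeed, $a\le b+c+1$ for the first kind and $a\ge b+c+2$ for the second, and once the kind is known, $l$ and $i$ are read off from the exponents. Their number is $i(i+1)+(l-1)_+(i+1)\ge\omega(p)$. Therefore
\begin{equation}\label{eq:omega}
 |E^+|\ge\sum_{p\in\Delta(E)}\omega(p).
\end{equation}

The diagonal monomials of degree $\tau$ form a distributive lattice $\mathcal L_\tau$. Namely, they correspond to the vectors $0\le s_1\le\dots\le s_{d-3}\le\tau$ with $s_{d-3}\equiv\tau\pmod2$, and $\curle$ is the coordinatewise order, since $s_{d-2}=(s_{d-3}+\tau)/2$. In these coordinates,
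\[
 4\omega=(\tau-s_{d-4})^2-(s_{d-3}-s_{d-4})^2 .
\]
The partial derivatives of this expression are $\le0$ on the convex set $s_{d-4}\le s_{d-3}\le\tau$. So $\omega$ is non-increasing on $\mathcal L_\tau$. By the FKG inequality, \eqref{eq:omega} remains true if each $\omega(p)$ is replaced with the mean $\bar\omega_\tau$ of $\omega$ over $\mathcal L_\tau$, where $\tau=\deg p$.

Summation over all diagonal monomials gives
\[
 \sum_pq^{\deg p}=\frac1{(1-q)^{d-3}(1-q^2)},\qquad
 \sum_p\omega(p)\,q^{\deg p}=\frac{q^2(1+q+2q^2)}{(1-q)^{d-3}(1-q^2)^3}.
\]
The coefficients of $q^\tau$ are $\frac{\tau^{d-3}}{2(d-3)!}+O(\tau^{d-4})$ and $\frac{\tau^{d-1}}{2(d-1)!}+O(\tau^{d-2})$, respectively. Consequently, there is a constant $C=C(d)$ with two properties. First, $\bar\omega_\tau\ge\frac{(\tau-C)_+^2}{(d-1)(d-2)}$ for all $\tau$. Second, if $\Delta(E)$ is listed by increasing degree, then its $j$-th member has degree at least $t_j-C$, where $t_j=(2\,(d-2)!\,j)^{1/(d-2)}$. Hence
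\[
 |E^+|\ge\sum_{j=1}^r\frac{t_j^2-4Ct_j}{(d-1)(d-2)}\ge\frac{r\,t_r^2}{d(d-1)}-O(rt_r).
\]
The main term equals $\frac12\Phi(r)$.
\end{proof}

\begin{prop}\label{prop:higher}
If $d\ge4$ and $D$ is a staircase of size $n$, then $e(D)\le\frac14c_d\,n^{2-2/d}+O(n^{2-3/d})$.
\end{prop}
\begin{proof}
Let $r=|\Delta(D)|$ and $r'=|D_{d-3}|$. The map $u(xy)^i\mapsto ux^i$ embeds $\Delta(D)$ in $D_{d-2}$. So Lemma~\ref{lm:kappa} gives $r=O(n^{1-2/d})$ and $r'=O(n^{1-3/d})$.

For $p\in\Delta(D)$, let $\alpha(p)$ and $\beta(p)$ be the least exponents with $x^{\alpha(p)}p\notin D$ and $y^{\beta(p)}p\notin D$. The disjoint sets $(D:x^{\alpha(p)})^+$ and $(D:y^{\beta(p)})^-$ consist of monomials that escape $p$. The number of diagonal monomials in $D:x^{\alpha(p)}$ is
\[
 r_\alpha(p)=\#\{p'\in\Delta(D)\mid\alpha(p')>\alpha(p)\},
\]
and $r_\beta(p)$ is defined in the same way. By Lemma~\ref{lm:iso},
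\begin{equation}\label{eq:two-sums}
 e(D)\le\frac12\sum_p\bigl(n-\Phi(r_\alpha(p))\bigr)+\frac12\sum_p\bigl(n-\Phi(r_\beta(p))\bigr)+O(n^{2-3/d}).
\end{equation}

As $D$ is closed under division, both $\alpha(u(xy)^i)$ and $\beta(u(xy)^i)$ decrease strictly with $i$. So each of the functions $\alpha,\beta$ takes any value at most $r'$ times. If $\Delta(D)$ is listed by decreasing $\alpha$, then its $j$-th member has $r_\alpha\ge j-r'$, and likewise for $\beta$. Therefore each sum in \eqref{eq:two-sums} is at most
\[
 r'n+\sum_{j\ge1}(n-\Phi(j))_+\le r'n+\int_0^\infty(n-\Phi(s))_+\,ds .
\]
Put $n=k^d/d!$ with $k$ real, and substitute $s=t^{d-2}/(2\,(d-2)!)$. The integral becomes
\[
 \int_0^k\frac{k^d-t^d}{d!}\cdot\frac{t^{d-3}}{2\,(d-3)!}\,dt=\frac{k^{2d-2}}{4\,((d-1)!)^2}=\tfrac14c_d\,n^{2-2/d}.\qedhere
\]
\end{proof}

Note that $\frac14c_3=(3/4)^{4/3}$. The lower bound \eqref{eq:lower} is thus matched by Theorem~\ref{thm:three} for $d=3$, and by Corollary~\ref{cl:reduction} and Proposition~\ref{prop:higher} for $d\ge4$. This proves our main result.

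\begin{thm}\label{thm:main}
For every $d\ge3$,
\[
 \dim\cH^n_d=\frac{d^2}{4\,(d!)^{2/d}}\;n^{2-2/d}+O(n^{2-3/d}).
\]
The same formula holds for the dimension of the punctual Hilbert scheme.
\end{thm}

\section{The largest tangent space}\label{sect:tangent}

\noindent
We now count tangent vectors by choosing one matrix at a time, as in Theorem~\ref{thm:bound}. For $J\in\cH^n_d$ and $0\le j\le d-2$, set
\[
 e_j(J)=\dim\End_{\BC[x_{j+1},\dots,x_d]}(S/J).
\]
In particular, $e_0(J)=n$. For $d=3$, the idea of viewing a $B$-stable ideal as a $\BC[y,z]$-module comes from~\cite{rs,mr}.

\begin{lm}\label{lm:tangent}
$\dim T_J\cH^n_d\le e_{d-2}(J)+\sum_{j=0}^{d-2}e_j(J)$.
\end{lm}
\begin{proof}
Let $P=(X_1,\dots,X_d)$ be as in \eqref{eq:comm}. Then $T_P\cC$ consists of the tuples $(X'_i)$ with $[X'_i,X_j]+[X_i,X'_j]=0$ for all $i,j$. The image of the map
\[
 (X'_{d-1},X'_d)\mapsto[X'_{d-1},X_d]+[X_{d-1},X'_d]
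\]
is the orthogonal complement, under the trace form, of the centraliser of $X_{d-1},X_d$. So its kernel has dimension $n^2+e_{d-2}(J)$. For $1\le j\le d-2$, the matrices $X'_{j+1},\dots,X'_d$ determine $X'_j$ up to an element of the centraliser of $X_{j+1},\dots,X_d$. Hence $\dim T_P\cC\le n^2+e_{d-2}(J)+\sum_{j=1}^{d-2}e_j(J)$, and \eqref{eq:comm} applies.
\end{proof}

\begin{lm}\label{lm:ej}
Let $J$ be $B$-stable of colength $n\le h_d(k)$, where $k\in\BN$. Then
\[
 e_j(J)\le\sum_{\tau=0}^{k-1}N_\tau\binom{\tau+j}{j}\qquad(0\le j\le d-2).
\]
\end{lm}
\begin{proof}
For $j=0$ this is the hypothesis, so let $j\ge1$. Let $D$ be the staircase of $J$, and put $v=x_{j+1}$ and $t_b=\kappa_j(D:v^b)$ for $b\in\BN$. The sequence $(t_b)$ is non-increasing and eventually zero. By Lemma~\ref{lm:kappa}, $t_0\le k$ and $|D:v^b|\ge h_d(t_b)$.

The $\BC[x_{j+1},\dots,x_d]$-module $S/J$ is generated by $D_j$. Exactly $h_j(t_{b-1})-h_j(t_b)$ of these generators are killed by $v^b$ but not by $v^{b-1}$. An endomorphism sends each of them into the kernel of $v^b$, which has dimension $n-|D:v^b|$. Thus
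\begin{equation}\label{eq:riemann}
 e_j(J)\le\sum_{b\ge1}\bigl(h_j(t_{b-1})-h_j(t_b)\bigr)\bigl(h_d(k)-h_d(t_b)\bigr).
\end{equation}

We claim that $t_{b-1}-t_b\le1$. We may assume that $t_{b-1}>1$. Let $E=D:v^{b-1}$. If $x_jp\in E_j$, then $vp\in E$. Using Lemma~\ref{lm:kappa} and \eqref{eq:pascal}, we get
\[
 h_j(t_b)\ge|E_j|-|E_{j-1}|\ge h_j(t_{b-1})-h_{j-1}(t_{b-1})=h_j(t_{b-1}-1),
\]
as claimed.

The $b$-th term of \eqref{eq:riemann} equals
\[
 \int_{t_b}^{t_{b-1}}\bigl(h_d(k)-h_d(t)\bigr)h'_j(t)\,dt+\iint_{t_b<s<t<t_{b-1}}h'_d(s)\,h'_j(t)\,ds\,dt .
\]
The step function $h'_d/h'_j$ is non-decreasing. So for $s<t$ we have $h'_d(s)h'_j(t)\le h'_d(t)h'_j(s)$, and therefore
\[
 h'_d(s)h'_j(t)\le\sqrt{(h'_dh'_j)(s)\,(h'_dh'_j)(t)}\le\tfrac12\bigl((h'_dh'_j)(s)+(h'_dh'_j)(t)\bigr).
\]
By the claim, the double integral is at most $\frac12\int_{t_b}^{t_{b-1}}h'_dh'_j$. Now sum over $b$, enlarge $[0,t_0]$ to $[0,k]$, and integrate by parts:
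\[
 e_j(J)\le\int_0^k\Bigl(\bigl(h_d(k)-h_d\bigr)h'_j+\tfrac12h'_dh'_j\Bigr)=\int_0^kh'_d\,\bigl(h_j+\tfrac12h'_j\bigr).
\]
On $(\tau,\tau+1)$, we have $h'_d=N_\tau$, and the mean of $h_j+\frac12h'_j$ is $h_j(\tau+1)=\binom{\tau+j}{j}$.
\end{proof}

\begin{thm}\label{thm:BI}
Let $k\ge1$ and $n\le\binom{k+d-1}{d}$. Then every $J\in\cH^n_d$ satisfies
\[
 \dim T_J\cH^n_d\le N_{k-1}N_k=\binom{k+d-2}{d-1}\binom{k+d-1}{d-1}.
\]
For $n=\binom{k+d-1}{d}$, equality holds at $J=\m^k$.
\end{thm}
\begin{proof}
By Section~\ref{subs:borel}, we may take $J$ to be $B$-stable. With $N_{-1}=0$, one has
\[
 \binom{\tau+d-2}{d-2}=N_\tau-N_{\tau-1},\qquad
 \sum_{j=0}^{d-2}\binom{\tau+j}{j}=\binom{\tau+d-1}{d-2}=N_{\tau+1}-N_\tau .
\]
So Lemmas~\ref{lm:tangent} and~\ref{lm:ej} give
\[
 \dim T_J\cH^n_d\le\sum_{\tau=0}^{k-1}N_\tau(N_{\tau+1}-N_{\tau-1})=N_{k-1}N_k .
\]
Finally, $\Hom_S(\m^k,S/\m^k)$ contains $\Hom_\BC(\m^k/\m^{k+1},\m^{k-1}/\m^k)$, which has dimension $N_{k-1}N_k$.
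\end{proof}

Adding a reduced point to a subscheme increases the dimension of the tangent space by $d$. Hence $\max_J\dim T_J\cH^n_d$ increases with $n$, and Theorems~\ref{thm:main} and~\ref{thm:BI} imply

\begin{cl}
For $d\ge3$, one has $\max_J\dim T_J\cH^n_d=c_d\,n^{2-2/d}+O(n^{2-3/d})$. The ratio of\/ $\dim\cH^n_d$ to this maximum tends to $\frac14$ as $n\to\infty$.
\end{cl}

\section{An exception and some questions}

\noindent
The separate treatment of $d=3$ is needed because Lemma~\ref{lm:iso} fails there.

\begin{ex}
Let $d=3$ and $E=\{\mu\mid\mu\curle(xy)^{r-1}\}$. This is the staircase of $\m^{2r-1}+(x^r)$, and it has $r$ diagonal monomials. Here $|E^+|=\frac12r^3+O(r^2)$, while $\frac12\Phi(r)=\frac23r^3$. Lemma~\ref{lm:young} makes up the deficit by allowing $z$ in condition $(+)$.
\end{ex}

Our methods leave the following questions unanswered.
\begin{enumerate}
\item Does $\bigl(\dim\cH^n_3-(3n/4)^{4/3}\bigr)/n$ have a limit?
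\item For large $n$, is the general subscheme in a component of maximal dimension supported at a single point?
\item Do Theorems~\ref{thm:main} and~\ref{thm:BI} hold in positive characteristic, where the monomials outside a $B$-stable ideal need not form a staircase?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{bi} {\sc J.~Brian\c con} and {\sc A.~Iarrobino}.
Dimension of the punctual Hilbert scheme, {\it J. Algebra}, {\bf 55}\,(1978), 536--544.

\bibitem{cggs} {\sc A.~Craw}, {\sc S.~Gammelgaard}, {\sc \'A.~Gyenge} and {\sc B.~Szendr\H oi}.
Punctual Hilbert schemes for Kleinian singularities as quiver varieties, {\it Algebr. Geom.}, {\bf 8}\,(2021), 680--704.

\bibitem{fkg} {\sc C.M.~Fortuin}, {\sc P.W.~Kasteleyn} and {\sc J.~Ginibre}.
Correlation inequalities on some partially ordered sets, {\it Comm. Math. Phys.}, {\bf 22}\,(1971), 89--103.

\bibitem{gr} {\sc M.~Green}.
Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann, in: ``{\it Algebraic curves and projective geometry}'', Lecture Notes in Math. {\bf 1389}, Springer, 1989, 76--86.

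\bibitem{har} {\sc R.~Hartshorne}.
Connectedness of the Hilbert scheme, {\it Publ. Math. IH\'ES}, {\bf 29}\,(1966), 5--48.

\bibitem{iar} {\sc A.~Iarrobino}.
Reducibility of the families of $0$-dimensional schemes on a variety, {\it Invent. Math.}, {\bf 15}\,(1972), 72--77.

\bibitem{js} {\sc J.~Jelisiejew} and {\sc K.~\v Sivic}.
Components and singularities of Quot schemes and varieties of commuting matrices, {\it J. Reine Angew. Math.}, {\bf 788}\,(2022), 129--187.

\bibitem{lns} {\sc P.D.~Levy}, {\sc N.V.~Ngo} and {\sc K.~\v Sivic}.
Commuting varieties and cohomological complexity theory, arXiv:2105.07918.

\bibitem{lus} {\sc G.~Lusztig}.
Quivers, perverse sheaves, and quantized enveloping algebras, {\it J. Amer. Math. Soc.}, {\bf 4}\,(1991), 365--421.

\bibitem{mr} {\sc O.~Mackenzie} and {\sc F.~Rezaee}.
A proof of the Brian\c con--Iarrobino conjecture in three dimensions, preprint, 2025.

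\bibitem{py} {\sc D.~Panyushev} and {\sc O.~Yakimova}.
Nilpotent subspaces and nilpotent orbits, {\it J. Aust. Math. Soc.}, {\bf 106}\,(2019), 104--126.

\bibitem{rs} {\sc R.~Ramkumar} and {\sc A.~Sammartano}.
On the tangent space to the Hilbert scheme of points in $\mathbf P^3$, {\it Trans. Amer. Math. Soc.}, {\bf 375}\,(2022), 6179--6203.

\end{thebibliography}
\end{document}
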